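# Collisions of polynomial orbits in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two complex polynomials of degree at least 2 whose orbits meet in an infinite set have a common iterate. This fails in characteristic $p$. Coccia, Ghioca, Lee & Nam conjectured that the exceptions are conjugate to additive polynomials with commuting iterates. We prove the first half of this conjecture, disprove the second half, and prove a replacement for it. We also prove the dynamical Mordell–Lang conjecture in characteristic $p$ for every map $(x,y)\mapsto(f(x),g(y))$ with polynomials of degree at least 2 that are not both subadditive. The main tool is a normal form for infinite chains of composition collisions, valid also in the wild and inseparable cases.

## 1. Introduction

Ritt (1922) determined the collisions $g\circ h=g^*\circ h^*$ of complex polynomials. Ghioca, Tucker & Zieve (2008, 2012) drew a dynamical conclusion from his work. Write $f^n$ for the $n$th iterate of $f$, and $O_f(\alpha)=\{f^n(\alpha):n\ge0\}$ for the orbit of $\alpha$. If $f,g\in\mathbb C[x]$ have degree at least 2 and $O_f(\alpha)\cap O_g(\beta)$ is infinite, then $f$ and $g$ have a common iterate.

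For equal degrees, this is a case of the dynamical Mordell–Lang conjecture. For the map $\Phi=(f,g)$, a point $P$ and a plane curve $C$, that conjecture says that the *return set*
$$R=\{n\ge0:\Phi^n(P)\in C\}\tag{1.1}$$
is a finite union of arithmetic progressions, singletons included. Xie (2017) proved it for all polynomial maps of the plane over $\overline{\mathbb Q}$.

Both statements fail in characteristic $p$. For $f=x^2+x$ and $g=x^2+t^2+t$ over $\mathbb F_2(t)$, we have $f^n(t)=g^n(0)$ whenever $n$ is a power of 2, but there is no common iterate. Coccia, Ghioca, Lee & Nam (2024) found this and many other examples. In their Section 1.3, they conjectured the following for polynomials of degree at least 2 that have orbits with infinite intersection and no common iterate.

- **(C1)** $f$ and $g$ are linearly conjugate to additive polynomials $\tilde f$ and $\tilde g$.
- **(C2)** These can be chosen so that $\tilde f^m$ and $\tilde g^m$ commute for some $m\ge1$.

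They reduced the problem to equal degrees, and named the lack of a Ritt theory in characteristic $p$ as one of the obstacles.

We settle this conjecture. Theorem 8.2 proves (C1), and Example 8.3 refutes (C2) for every $p$. The correct replacement for (C2), also in Theorem 8.2, is that $\tilde f$ and $\tilde g$ both commute with one additive polynomial of degree at least 2.

The proof passes through a result on arbitrary curves. By Theorem 6.4, an irreducible curve containing infinitely many points of an orbit of $(f,g)$ is periodic, unless both polynomials are subadditive (Definition 2.1). In particular, the characteristic zero statement about (1.1) holds whenever one of the degrees is not a power of $p$. Table 1 summarizes the results. None of them assumes tameness or separability.

| conditions on $f,g$ | irreducible curve with infinitely many orbit points | two orbits with infinite intersection |
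|---|---|---|
| not both subadditive | periodic | common iterate |
| both subadditive, not both conjugate to additive polynomials | not determined here | common iterate |
| both conjugate to additive polynomials | need not be periodic | common iterate, or additive conjugates that commute with a third additive polynomial |

*Table 1: Results for polynomials of degree at least 2 in characteristic $p$.*

Two steps of our proof follow a principle of the normal form of von zur Gathen (2014) for Ritt's Second Theorem. It replaces "up to linear transformations" by uniquely determined parameters, one of which is a shift. An infinite intersection of orbits produces a whole array of collisions between iterates of $f$ and $g$. Their degrees are not coprime, so neither that normal form nor the version of Ritt's theorem by Zannier (1993) applies. But the principle does. Uniqueness of the shift lets us glue neighboring collisions (Lemma 2.4 and Theorem 4.1), and uniqueness of the parameters in Theorem 3.2 lets us compare $f$ with $g$.

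Several other ideas are borrowed. Chains of preimages of $C$ appear in Ghioca, Tucker & Zieve (2008) and Xie (2017). Pakovich (2016, 2018) showed over $\mathbb C$ that fibre products of genus zero and large degree force Galois closures of small genus. Subadditive polynomials are studied by Bridy (2016). The disc argument in Lemma 6.1 follows Benedetto (2007). Conjugating an additive polynomial into a power of the Frobenius map goes back to Drinfeld; see Yu (2003).

The dynamical Mordell–Lang problem in characteristic $p$ is described in Bell, Ghioca & Tucker (2016), Chapter 13. Corvaja, Ghioca, Scanlon & Zannier (2021) treat endomorphisms of semiabelian varieties, and Yang (2024) certain liftings of the Frobenius map. The closest result to Theorem 6.4 is by Xie & Yang (2025), who handle split maps whose factors have distinct degrees. Their method needs two different speeds of height growth and does not reach equal degrees. Yang & Zheng (2026) point to the failure of Siegel's theorem as an obstacle in characteristic $p$; Section 5 deals with this.

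## 2. Towers of decompositions

All fields have characteristic $p>0$, and the polynomials $f$ and $g$ have degree at least 2. We write $d=\deg f$, and $d_f$ for the separable degree of $f$. Thus $d_f=1$ means that $f$ is purely inseparable, that is, conjugate to $x^d$ with $d$ a power of $p$. Conjugation is by linear polynomials over an algebraic closure. A polynomial is *original* if it vanishes at 0, and the *shift* of $f$ by $b$ is $f^{[b]}=f(x+b)-f(b)$.

**Definition 2.1.** A polynomial is *additive* if it has the form $\sum a_ix^{p^i}$. We call $f$ *subadditive* if
$$f(x^k+b)=\varphi(x)^k+b\tag{2.1}$$
for some additive $\varphi$, some constant $b$, and some $k\ge1$ prime to $p$. We call $f$ *multiplicative* if $f\circ\pi=\pi\circ x^d$ for a nonconstant Laurent polynomial $\pi$. All coefficients may lie in an algebraic closure.

Let $\kappa$ be an algebraically closed field with $f\in\kappa[x]$. Let $x_0$ be transcendental over $\kappa$, and $\Omega$ an algebraic closure of $\kappa(x_0)$. We choose $x_i\in\Omega$ for $i\in\mathbb Z$ with $f(x_{i+1})=x_i$. Unless stated otherwise, automorphisms fix $\kappa$.

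We write $\langle u_1,\dots,u_r\rangle$ for the perfect closure of $\kappa(u_1,\dots,u_r)$ in $\Omega$. If it differs from $\kappa$, we call it a *curve field*. It has the genus and the places of $\kappa(u_1,\dots,u_r)$. Degrees and ramification indices of extensions of curve fields are those of the associated separable covers. We set
$$X_i=\langle x_i\rangle,\qquad X=\bigcup_iX_i,$$
so that $[X_{i+1}:X_i]=d_f$. The substitution $x_{i+1}\mapsto x_i$ extends to an automorphism $s$ of $\Omega$.

The poles of $x_0$ are the *infinite places*; $s$ preserves them. For a curve field $E$ that contains an element with the same poles as $x_0$, we set
$$\chi(E)=2\,\mathrm{genus}(E)-2+\#\{\text{infinite places of }E\}.$$
We call $E$ *flat* if $\chi(E)\le0$. Then $E$ has genus 0. It is a *line* if it has one infinite place, and a *torus* if it has two. A line is $\langle z\rangle$ for a coordinate $z$ with its pole at infinity, and $z$ is unique up to affine maps and powers of the Frobenius map. A directed union of flat curve fields is also called flat.

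**Fact 2.2** (Hurwitz, Castelnuovo; see Stichtenoth 2009, Chapter 3).

(i) If $E\subseteq E'$, then $\chi(E')\ge[E':E]\,\chi(E)$.

(ii) If $E=E_1E_2$, where $E_i$ has genus $g_i$ and index $n_i$ in $E$, then $E$ has genus at most $n_1g_1+n_2g_2+(n_1-1)(n_2-1)$.

**Lemma 2.3.** *There is a function $c$ with the following properties.*

(i) *If $E$ is generated by subfields of genus 0 and index at most $n$, one of which is flat, then $\chi(E)\le c(n)$.*

(ii) *If $E_0\subseteq E_1\subseteq\cdots$ have unbounded degree over $E_0$, and all satisfy the assumption of* (i) *with the same $n$, then all are flat.*

*Proof.* At most $1+\log_2n$ of the subfields generate $E$, so Fact 2.2(ii) bounds its genus. It has at most $2n$ infinite places. This shows (i), and (ii) follows from Fact 2.2(i). ∎

A *translation cover* is an extension of lines $\langle\varphi(z)\rangle\subseteq\langle z\rangle$ with $\varphi$ additive. A *Kummer cover* is an extension of lines $\langle z^n\rangle\subseteq\langle z\rangle$ with $p\nmid n$.

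**Lemma 2.4.** *Consider only automorphisms that preserve the infinite places.*

(i) *A finite group of automorphisms of a line is $V\rtimes C$, where $V$ consists of translations and $C$ is cyclic of order prime to $p$. If $V\ne1$, then $\#V>\#C$, and every surjection onto $V\rtimes C$ from another such group preserves $\#C$.*

(ii) *A profinite group acting faithfully and continuously on a directed union of lines is either procyclic of order prime to $p$, or is $V\rtimes C$ with $V\ne1$ abelian pro-$p$ and $C$ finite cyclic of order prime to $p$.*

(iii) *A Galois extension of lines is a translation cover if its degree is a power of $p$, and a Kummer cover if its degree is prime to $p$. Every extension of tori is abelian.*

(iv) *A composition of translation covers is a translation cover.*

(v) *If $E_0\subseteq E_1\subsetneq E_2\subseteq E_3$ are lines, and $E_2/E_0$ and $E_3/E_1$ are Kummer covers, then so is $E_3/E_0$.*

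*Proof.* (i) An automorphism of finite order of $\langle z\rangle$ preserves $\kappa(z)$, so it is affine. An element $\gamma\ne1$ of $C$ acts on $V$ as a scalar different from 1. Hence $C$ acts freely on $V\setminus\{0\}$, and the commutators of $\gamma$ with $V$ fill out $V$. A homomorphism that kills $\gamma$ therefore kills $V$.

(ii) follows by passing to the limit, and (iii) from (i) and the fact that finite maps $\mathbb G_m\to\mathbb G_m$ are monomials. (iv) holds because compositions of additive polynomials are additive.

(v) A nontrivial Kummer cover has exactly one finite ramified place, and this determines the shift of its coordinate. For both given covers, this place is determined by $E_2/E_1$. Thus if $E_3=\langle z\rangle$ and $E_1=\langle z^n\rangle$, then $E_0$ is also generated by a power of $z$. ∎

**Lemma 2.5.** *Let $d_f\ge2$. There is a largest flat subfield $\Lambda=\Lambda_f$ of $\Omega$ containing $X$. If an automorphism $\sigma$ of $\Omega$ preserves the infinite places, then $\sigma\Lambda=\Lambda$ if and only if $X\cdot\sigma X$ is flat. In particular, $s\Lambda=\Lambda$, and $\Lambda/X$ is Galois.*

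*Proof.* Let $E_1,E_2\supseteq X_0$ be curve fields with $E_1X$ and $E_2X$ flat. The index of $E_iX_m$ in $E_1E_2X_m$ is bounded independently of $m$. By Lemma 2.3, $E_1E_2X$ is flat. Hence $\Lambda$ exists.

If $X\cdot\sigma X$ is flat, then $\sigma X\subseteq\Lambda$. Since $\sigma\Lambda$ is the largest flat field containing $\sigma X$, we have $\Lambda\subseteq\sigma\Lambda$, and equality follows by symmetry. The converse is clear. ∎

## 3. Normal form for special polynomials

**Definition 3.1.** A polynomial $f$ with $d_f\ge2$ is *special* if there is a curve field $E\supseteq X_0$ so that $EX_m/E$ is Galois for all $m$.

This does not depend on the choice of the $x_i$, since all choices are conjugate.

**Theorem 3.2.** *Let $f$ be special. Then $\Lambda/X_0$ is Galois, its group $G$ has an abelian open subgroup, and one of the following holds.*

(i) (First Case) *$d$ is not a power of $p$, and $f$ is multiplicative.*

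(ii) (Second Case) *$d$ is a power of $p$, $G=V\rtimes C$ as in Lemma 2.4(ii), and $f$ satisfies* (2.1) *with $k=\#C$. The fixed field of $V$ is*
$$Z_f=\langle(x_0-b)^{1/k}\rangle.$$
*Thus $\Lambda/X_0$ uniquely determines $k$, and also $b$ if $k\ge2$. A finite Galois subextension of $\Lambda/X_0$ either lies in $Z_f$, or has degree divisible by $p$ and contains $Z_f$ as its largest subextension of degree prime to $p$.*

*Proof.* The degrees $[EX_i:X_i]$ decrease, so they equal some $n$ for all large $i$. For such an $i$, the fields $EX_i$ and $X$ are linearly disjoint over $X_i$. Every conjugate of $x_m$ over $X_i$ is then a conjugate over $EX_i$, and lies in $EX_m$. The normal closure of $X_m/X_i$ thus has degree at most $n$ over each conjugate of $X_m$. It is flat by Lemma 2.3. By Lemma 2.5, $\Lambda/X_i$ is Galois, and applying $s^i$ shows that $\Lambda/X_0$ is Galois.

Suppose first that $\Lambda$ contains a torus. The subgroup $G^0$ fixing both infinite places is abelian of index 2. Its fixed field is a torus $\langle z_0\rangle$, and we can choose $z_0$ so that $x_0=\pi(z_0)$ with $\pi=a(x+1/x)+b$. Let $z_1=s^{-1}z_0$. Then $x_1=\pi(z_1)$, and $\langle z_1\rangle$ is the fixed field of $G^0\cap\mathrm{Gal}(\Lambda/X_1)$, so it contains $z_0$. As $z_0$ has no finite zero or pole, we find $z_0=cz_1^{\pm d}$. Since $\pi(1/x)=\pi(x)$, we may take the positive sign, and rescaling removes $c$. Thus $f$ is multiplicative. The degree $d_f\ge2$ is prime to $p$, and (i) holds.

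Now let $\Lambda$ be a union of lines. If $G$ is procyclic of order prime to $p$, then $X_2/X_0$ is a Kummer cover. Hence $f=a(x-b)^d+b$, and again (i) holds.

Otherwise $G=V\rtimes C$. The fixed field of $V$ is a Kummer cover $\langle z_0\rangle$ of $X_0$, with $x_0=z_0^k+b$. For $z_1=s^{-1}z_0$, the field $\langle z_1\rangle$ is the fixed field of the Sylow $p$-subgroup $V\cap\mathrm{Gal}(\Lambda/X_1)$ of $\mathrm{Gal}(\Lambda/X_1)$. It is therefore a translation cover of $\langle z_0\rangle$. So $z_0=\varphi(z_1)+c$, where $\varphi$ is additive, a priori with fractional exponents $p^{-i}$ allowed. We have
$$f(x^k+b)=(\varphi(x)+c)^k+b.$$
Since $p\nmid k$, it follows that $\varphi$ is a polynomial, and $d$ is a power of $p$.

If $k=1$, we achieve $c=0$ by taking for $b$ a fixed point of $f$. If $k\ge2$ and $\zeta$ is a primitive $k$th root of unity, then $\varphi(\zeta x)+c=\zeta^d(\varphi(x)+c)$, so that $c=0$. The last claim follows from Lemma 2.4(i). ∎

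**Lemma 3.3.** *If $d_f\ge2$ and $f$ is not special, then $\Lambda$ is a union of lines, and $\Lambda/X$ is finite.*

*Proof.* If $\Lambda$ contains a torus, then $f$ is special by Lemma 2.4(iii).

Suppose that $\Lambda/X$ is infinite, and take a finite Galois subextension whose group $\Gamma$ has more than $d^2$ elements. It equals $EX$, where $E/X_i$ is Galois with group $\Gamma$ for some $i\ge0$. For $m\ge i$, the group $\Gamma=V\rtimes C$ acts faithfully on the line $EX_m=\langle z_m\rangle$. We may assume that $z_m=\psi_m(z_{m+1})$ for a polynomial $\psi_m$ of degree $d_f$, which is $\Gamma$-equivariant.

If $V\ne1$, then $\#V>d$. The polynomial $\psi_m(x+y)-\psi_m(x)-\psi_m(y)+\psi_m(0)$ vanishes for more than $d$ values of $y$, so it is zero. Thus all steps $EX_{m+1}/EX_m$ are translation covers.

If $V=1$, then $\#C>d$. We put the fixed point of $C$ at $z_m=0$ for all $m$. The exponents occurring in $\psi_m$ are then congruent modulo $\#C$, so that $\psi_m$ is a monomial.

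In both cases, all $EX_m/E$ are Galois, and $f$ is special. ∎

## 4. Collisions of two towers

We now take a second polynomial $g$ and elements $y_j\in\Omega$ with $g(y_{j+1})=y_j$, where $y_0$ has the same poles as $x_0$. We set $Y_j=\langle y_j\rangle$ and $Y=\bigcup Y_j$. When $x_0=y_0$ and $X_iY_j$ is a line, it describes a collision $f^i\circ u=g^j\circ w$. The following says that, apart from the special polynomials, one of $u$ and $w$ has bounded separable degree.

**Theorem 4.1.** *Let $d_f,d_g\ge2$, and let $XY$ be flat. Then either $f$ and $g$ are both special, or there is an $M$ so that*
$$\min\{[X_iY_j:X_i],\,[X_iY_j:Y_j]\}\le M\quad\text{for all }i,j\ge0.\tag{4.1}$$

*Proof.* By maximality, $\Lambda_f=\Lambda_g=\Lambda$. If $g$ is special, then $\Lambda$ is abelian over some curve field by Theorem 3.2, so that $f$ is special, and conversely. We assume that neither is special. By Lemma 3.3, $\Lambda$ is a union of lines and is finite over $X$ and over $Y$.

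*Step 1: we may assume $X=Y=\Lambda$.* Take a curve field $E\supseteq X_0$ with $EX=\Lambda$, and an $m$ with $sE\subseteq EX_m$. The lines $\hat X_i=s^{m-i}(EX_m)$ increase with $i$ and have union $\Lambda$. They have constant degree over $X_i$, and $s\hat X_{i+1}=\hat X_i$. We treat $Y$ in the same way. It suffices to prove (4.1) for the new towers, and we drop the hats. There is now an $i_0$ with $Y_0\subseteq X_{i_0}$. For $i<i_0$ we have $[X_iY_j:Y_j]\le[X_{i_0}:Y_0]$, so only $i\ge i_0$ matters.

*Step 2: automorphism groups.* Let $A_i=\mathrm{Aut}(\Lambda/X_i)$ and $B_j=\mathrm{Aut}(\Lambda/Y_j)$. The profinite groups $A_i$ are open in $A_0$ for $i\ge0$, are isomorphic to each other via $s$, and have trivial intersection. We apply Lemma 2.4(ii).

If $A_0=V\rtimes C$, then $A_i\subseteq V$ for large $i$, so $A_0$ is abelian pro-$p$. If $A_0$ is procyclic, then it is torsion-free, because a subgroup of prime order would lie in every $A_i$. The same holds for $B_0$, which shares an open subgroup with $A_0$. Hence there are two possibilities:

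- (a) all $A_i$ and $B_j$ are abelian pro-$p$ groups;
- (b) all are torsion-free procyclic groups of order prime to $p$.

*Step 3: large degree forces Galois steps.* Let $N_{i,m}$ be the compositum of the $A_i$-conjugates of $X_{i+m}$. We claim that for each $m$ there is an $M(m)$ with the following property.

> If $X_i\subseteq E\subseteq\Lambda$ is a curve field with $[E:X_i]\ge M(m)$, then each $\sigma\in\mathrm{Gal}(\Omega/E)$ agrees on $N_{i,m}$ with an element of $A_i$.

Using $s$, we may assume $i=0$. The sets
$$\Sigma_n=\{\sigma\in\mathrm{Gal}(\Omega/X_0):X_n\cdot\sigma X_n\text{ is flat}\}$$
are closed and decreasing. By Lemma 2.5, their intersection is the stabilizer $\Sigma$ of $\Lambda$. By compactness, some $\Sigma_n$ lies in the open set $\Sigma\cdot\mathrm{Gal}(\Omega/N_{0,m})$.

Let $\sigma$ fix $E$. The lines $EX_n$ and $\sigma(EX_n)$ have index at most $d^n$ in their compositum, so that $\chi(EX_n\cdot\sigma X_n)\le c(d^n)$. This field has degree at least $[E:X_0]/d^{2n}$ over $X_n\cdot\sigma X_n$. If $[E:X_0]>c(d^n)d^{2n}$, then Fact 2.2(i) shows that $\sigma\in\Sigma_n$. This proves the claim.

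In particular, $EX_{i+m}/E$ is Galois, and its group is a subquotient of $A_i$. By Lemma 2.4(iii), it is a translation cover in case (a), and a Kummer cover in case (b). We take $M(m)\ge2$ large enough for the analogous statements about $Y$ to hold as well.

*Step 4: gluing.* In case (a), let $m=1$. In case (b), let $e$ be the order of the group induced by $B_0$ on the $B_0$-conjugates of $Y_1$. Since $B_0$ is compact and torsion-free, there is an $m\ge2$ so that
$$\beta\in B_t\text{ and }\beta^e\in B_{t+m}\ \Longrightarrow\ \beta\in B_{t+1}.\tag{4.2}$$

Suppose that both degrees in (4.1) are at least $M(m)$, for some $i\ge i_0$ and $j\ge0$. Set $E_t=X_iY_t$, so that $E_0=X_i$. For $0\le t\le j$ we have $[E_t:Y_t]\ge[E_j:Y_j]\ge M(m)$. Thus Step 3 applies to all $E_{t+m}/E_t$ with $0\le t\le j$, and also to $E_jX_{i+m}/E_j$.

In case (a), Lemma 2.4(iv) shows that $E_jX_{i+1}/X_i$ is a translation cover, and hence so is $X_{i+1}/X_i$. Using $s$, this holds for every $i$. Then $\Lambda/X_0$ is abelian and $f$ is special, a contradiction.

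In case (b), we first show that
$$0\le t\le j\text{ and }E_t\ne E_{t+1}\ \Longrightarrow\ E_{t+1}\ne E_{t+m}.\tag{4.3}$$
Take $\sigma\in\mathrm{Gal}(\Omega/E_t)$ that is nontrivial on $Y_{t+1}$, and $\beta\in B_t$ agreeing with it as in Step 3. Then $\sigma^e$ fixes $E_{t+1}$. By (4.2), it does not fix $Y_{t+m}$. This proves (4.3).

Let $t_1<\dots<t_r$ be the indices $t$ with $0\le t<j$ and $E_t\ne E_{t+1}$. We have $r\ge1$, since $E_j\ne E_0$. The extension $E_{t_1+m}/E_0$ is a Kummer cover, because $E_{t_1}=E_0$. By (4.3),
$$E_0\subseteq E_{t_{a+1}}=E_{t_a+1}\subsetneq E_{t_a+m}\subseteq E_{t_{a+1}+m}.$$
Lemma 2.4(v) shows inductively that $E_{t_r+m}/E_0$ is a Kummer cover.

The compositum $X_{i+m}Y_{j+m}$ is Galois over $E_j$ of degree prime to $p$, so it is a Kummer cover of $E_j$. Since $E_j\subsetneq E_{t_r+m}\subseteq X_{i+m}Y_{j+m}$, one more application of Lemma 2.4(v) shows that it is a Kummer cover of $X_i$. Hence $X_{i+2}/X_i$ is a Kummer cover, and using $s$, this holds for every $i$. Gluing these covers shows that $\Lambda/X_0$ is abelian, again a contradiction. ∎

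## 5. Orbits on curves: the hyperbolic case

We fix the following data for this section and the next. The points $\alpha$ and $\beta$ have infinite orbits under $f$ and $g$, and $P=(\alpha,\beta)$. The curve $C$ is geometrically irreducible, and the return set $R$ in (1.1) is infinite. Thus $C$ is neither horizontal nor vertical. Everything is defined over a finitely generated field $K$, which we may replace by a finite extension at any time. We set $\kappa=\overline K$.

The prime divisors of a normal projective model of $K$ define a Weil height $h$ on $\kappa$. There are only finitely many elements of bounded height in $K$; see Xie & Yang (2025), Section 2.2. Hence there is a divisorial place $v$ with $|f^n(\alpha)|_v\to\infty$. Furthermore, $h(f^n(\alpha))$ and $h(g^n(\beta))$ have the orders of magnitude $(\deg f)^n$ and $(\deg g)^n$. The heights of the two coordinates on $C$ bound each other linearly, so that
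$$\deg f=\deg g=d.$$

We take elements of $K$ that reduce to a transcendence basis of the residue field of $v$, and let $k_0\subseteq\kappa$ be the algebraic closure of the field they generate. Then $L=k_0K$ is a function field of one variable over $k_0$, and $v$ extends to a place of $L/k_0$. The height $h_L$ of $L/k_0$ vanishes exactly on $k_0$, and $h_L(f^n(\alpha))\to\infty$.

To produce towers, we fix a nonprincipal ultrafilter $\mathcal U$ on $R$. Let $x_i$ and $y_j$ be the classes of the sequences $(f^{n-i}(\alpha))_{n\in R}$ and $(g^{n-j}(\beta))_{n\in R}$ in the ultrapower $K^{\mathcal U}$. They are transcendental over $\kappa$, and we take $\Omega$ inside $\kappa^{\mathcal U}$. Let $C_{ij}$ be the curve with generic point $(x_i,y_j)$ over $\kappa$. It contains $(f^{n-i}(\alpha),g^{n-j}(\beta))$ for $\mathcal U$-almost all $n$, so it is defined over $K$. We have $C_{00}=C$, and $(f^i,g^j)$ maps $C_{ij}$ onto $C$.

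We speak of the *hyperbolic case* if, after enlarging $K$, the field $L^{\mathcal U}$ contains a function field $E$ of one variable over $L$ so that $x_0,y_0\in E$ and $\kappa E$ has genus at least 2.

**Lemma 5.1.** *We are in the hyperbolic case if*

(i) *$f$ or $g$ is purely inseparable, or*

(ii) *the normalization over $\kappa$ of some $C_{ij}$ with $i,j\ge0$ is neither $\mathbb A^1$ nor $\mathbb G_m$.*

*Proof.* Let $\ell\ge5$ and $\ell'$ be distinct primes different from $p$.

(i) Say $g=\lambda^{-1}\circ x^d\circ\lambda$ with $\lambda$ linear. We adjoin to $K$ an element $w$ with $w^\ell=\lambda(\beta)(\lambda(\beta)-1)$. Since $d$ is a power of $p$, the class $w_0$ of $(w^{d^n})_n$ satisfies
$$w_0^\ell=\lambda(y_0)(\lambda(y_0)-1).\tag{5.1}$$
This curve has genus $(\ell-1)/2\ge2$, and we take $E=L(x_0,y_0,w_0)$.

(ii) The normalization is finite over $C_{ij}$. Hence our points lift to points on it that are integral outside a finite set of places of $L$. It has a tower of abelian étale covers of degree prime to $p$ whose top has genus at least 2. In genus 0, with punctures at $0,1,\infty$, we use $w^\ell=u(u-1)$. In genus 1, with a puncture at the origin $O$, we pull back by multiplication by $\ell$. We then extract an $\ell'$th root of a function with divisor $\ell(Q)-\ell(O)$, where $Q$ has order $\ell$.

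A function field over $k_0$ has only finitely many abelian extensions of a given degree prime to $p$ that are unramified outside a given finite set. By the Chevalley–Weil theorem, all our points therefore lift to the top curve over one finite extension of $L$. Its function field is the required $E$. ∎

**Fact 5.2** (Samuel 1966a, 1966b).

(i) A smooth projective curve over $L$ of genus at least 2 with infinitely many $L$-rational points is isomorphic over $\kappa$ to a curve defined over $k_0$.

(ii) (de Franchis, Severi) A nonconstant morphism over $\kappa$ between curves defined over $k_0$, whose target has genus at least 2, is defined over $k_0$.

**Lemma 5.3.** *In the hyperbolic case, the following hold after enlarging $K$.*

(i) *There are unique function fields $W_0\subseteq W_1\subseteq\cdots$ over $k_0$, linearly disjoint from $\kappa$, with $\kappa W_m=\kappa E(x_m)$.*

(ii) *$\mathrm{Aut}(\kappa/L)$ acts on $W_m$ through a finite group $G_m$ that fixes $W_0$, and $[W_m:W_0]_{\rm sep}\le c\cdot\#G_m$ with $c$ independent of $m$.*

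(iii) *Each of $f$ and $g$ is purely inseparable or special.*

*Proof.* (i) Since $E(x_m)\subseteq L^{\mathcal U}$, its curve has infinitely many rational points. It has geometric genus at least 2. Existence follows from Fact 5.2(i), applied over a finite extension of $L$. Uniqueness and the inclusions follow from Fact 5.2(ii). We enlarge $K$ so that $W_0\subseteq E$.

(ii) The group $\mathrm{Aut}(\kappa/L)$ acts on $\kappa^{\mathcal U}$ coordinatewise and fixes $E(x_m)$. By uniqueness it preserves $W_m$. It fixes $W_0$, so the induced group $G_m$ is finite.

The inclusion $W_m\subseteq\kappa^{\mathcal U}$ is represented by points $Q_n$ on the curve of $W_m$, with $x_0(Q_n)=f^n(\alpha)$. The fixed rational function $x_0$ has bounded height $h_L$ on the $k_0$-points of this curve. Hence for almost all $n$, the point $Q_n$ is not defined over $k_0$, and it gives a $k_0$-embedding $\iota\colon W_m\to\kappa$. For almost all $n$, this embedding is equivariant for $\mathrm{Aut}(\kappa/L)$ and maps $W_0$ into $L$. Then $[L\cdot\iota W_m:L]_{\rm sep}=\#G_m$. By the Hurwitz formula, $[L:\iota W_0]_{\rm sep}\le\mathrm{genus}(L)-1$. Multiplying these degrees proves (ii).

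(iii) The fixed fields $W_m^{G_m}$ increase and have separable degree at most $c$ over $W_0$. From some $m_0$ on, they are purely inseparable over each other. Thus $W_m/W_{m_0}$ is normal for all $m\ge m_0$, and $f$ is special if $d_f\ge2$. The same argument applies to $g$. ∎

## 6. Arbitrary curves

The curve $C$ is *periodic* if $\Phi^m(C)\subseteq C$ for some $m\ge1$. We first give a criterion for good reduction. Discs are closed, and $D(r)$ is the disc of radius $r$ around 0.

**Lemma 6.1.** *Let $f$ be monic original over a complete algebraically closed nonarchimedean field, and fix $M$ and $r$. Suppose that for infinitely many $m$ there is a union $S_m$ of at most $M$ discs with*
$$f^{-m}(0)\subseteq S_m\subseteq f^{-m}(D(r)).$$
*Then all coefficients of $f$ are integral.*

*Proof.* Otherwise the largest absolute value $\rho$ of a root of $f$ exceeds 1. Let $D=D(\rho)$. Outside $D$ we have $|f(z)|=|z|^d$. The set $f^{-1}(D)$ is a proper subset of $D$ that contains 0 and a point of absolute value $\rho$. It therefore consists of at least two maximal discs, each of which maps onto $D$. Inductively, $f^{-n}(D)$ has at least $2^n$ maximal discs, and each meets $f^{-n}(0)$.

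Take $n$ with $2^n>M$, and $M+1$ points of $f^{-n}(0)$ in different maximal discs. They lie in $f^{-m}(0)$ for all $m\ge n$. Some two of them lie in one disc of $S_m$ for infinitely many $m$. No point of the smallest disc containing these two escapes to infinity, so this disc lies in $f^{-n}(D)$. This is a contradiction. ∎

**Lemma 6.2.** *Assume that $d_f,d_g\ge2$, that all $C_{ij}$ with $i,j\ge0$ have normalization $\mathbb A^1$, and that* (4.1) *holds. Then $C$ is periodic.*

*Proof.* We may assume $d_f\le d_g$. For each $j$, let $i=i(j)\ge j$ be minimal with $d_f^i\ge d_g^j$. We write $\kappa(x_i,y_j)=\kappa(t)$ with polynomials $x_i=u(t)$ and $y_j=w(t)$.

The ratio of the separable degrees of $u$ and $w$ is a constant multiple of $d_g^j/d_f^i$. By (4.1), both separable degrees are bounded independently of $j$. The ratio $\deg u/\deg w$ is a constant multiple of $d^{j-i}$, and one of $u$ and $w$ is separable. Hence $\deg u$ is bounded.

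*Case $d_f=d_g$.* Now $i=j$, and the curves $C_{ii}$ have bounded degree. The infinitely many points of $C$ with first coordinate in $\overline{\mathbb F}_p$ have bounded height $h$. Since $h(f(z))=d\,h(z)+O(1)$, and similarly for $g$, their preimages on $C_{ii}$ have height bounded independently of $i$.

An irreducible curve of degree $\delta$ is determined by $\delta^2+1$ of its points. By Cramer's rule, the equations of the $C_{ii}$ have bounded height. They are defined over $K$, so $C_{ii}=C_{i'i'}$ for some $i<i'$. Then $C_{ii}$ is periodic, and so is its image $C$.

*Case $d_f<d_g$.* Now $i-j\to\infty$ as $j\to\infty$. After conjugation, $f$ and $g$ are monic original. We fix any place of $L/k_0$ and work over the completed algebraic closure. Each coordinate on $C$ is integral over the polynomial ring in the other one. Hence on $C$ we have
$$\log^+|x|\le c(1+\log^+|y|),\qquad\log^+|y|\le c(1+\log^+|x|).\tag{6.1}$$
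We take $r\ge e^c$ so that $D(r)$ contains all roots of $f$ and $g$.

Consider $S=u(w^{-1}(D(r)))$. This is a union of boundedly many discs, because $w$ has bounded separable degree. If $f^i(u(t))=0$, then $|g^j(w(t))|\le r$ by (6.1), so that $|w(t)|\le r$. Thus $f^{-i}(0)\subseteq S$. If $|w(t)|\le r$, then $|g^j(w(t))|\le r^{d^j}$. By (6.1), $|f^i(u(t))|\le r_1^{d^j}$ for some $r_1\ge r$ independent of $j$, so that $|f^{i-j}(u(t))|\le r_1$. Hence
$$f^{-(i-j)}(0)\subseteq S\subseteq f^{-(i-j)}(D(r_1)).$$
By Lemma 6.1, $f$ has integral coefficients.

It follows that $f^{-i}(D(r))$ is a single disc, and $S'=w(u^{-1}(f^{-i}(D(r))))$ is a union of at most $\deg u$ discs. By (6.1), we have $g^{-j}(0)\subseteq S'\subseteq g^{-j}(D(r_2))$ with $r_2$ independent of $j$. So $g$ also has integral coefficients. Since the place was arbitrary, $f,g\in k_0[x]$.

Let $(a,b)\in C_{ij}$ with $a\in k_0$. Then $(f^i(a),g^j(b))\in C$ and $f^i(a)\in k_0$. Hence $h_L(g^j(b))=d^jh_L(b)$ is bounded independently of $j$ and $a$. But $b$ has degree at most $\deg u$ over $L$, so its height is either 0 or at least $1/\deg u$. For large $j$, we conclude that $b\in k_0$. Thus $C$ has infinitely many $k_0$-points and is defined over $k_0$.

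For large $n\in R$, the point $\Phi^n(P)$ is not defined over $k_0$, so it is a generic point of $C$ over $k_0$. For $n'>n$ in $R$, it follows that $\Phi^{n'-n}(C)\subseteq C$. ∎

**Lemma 6.3.** *If $f$ and $g$ are multiplicative and $d$ is not a power of $p$, then $C$ is periodic.*

*Proof.* We lift $P$ and $C$ via the two Laurent polynomials. We obtain an irreducible curve $C'\subseteq\mathbb G_m^2$ over $C$ that contains infinitely many points $Q_n=(a^{d^n},b^{d^n})$, where $|a|_v\ne1$. It suffices to show that $C'$ is periodic under the $d$th power map.

A subsequence of these $Q_n$ converges $v$-adically to a point $Q$ of the smooth projective model of $C'$, at which the first coordinate $z_1$ has a zero or a pole. We choose coprime integers $e_1,e_2$ so that $u=z_1^{e_1}z_2^{e_2}$ has order 0 at $Q$. If $u$ is constant on $C'$, then $C'$ is a coset of a subtorus. Some iterate maps it to a coset that meets $C'$, and $C'$ is periodic.

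Otherwise, we compare the orders of $u-u(Q)$ and $z_1$ at $Q$. In additive notation, this gives
$$v(u(Q_n)-u(Q))=Ad^n+B$$
for large $n$ in the subsequence, with rational $A>0$ and $B$. Here $u(Q_n)=u_0^{d^n}$, and $u_0$ is a unit at $v$. For $n<n'$ in the subsequence, we get $v(u_0^{d^{n'}-d^n}-1)=Ad^n+B$.

All positive values of $v(u_0^N-1)$ have the form $\varepsilon p^e$ with one fixed $\varepsilon$. Thus $Ad^n+B=\varepsilon p^e$ has solutions for infinitely many $n$. For $B\ne0$, this contradicts the finiteness of the solutions to the $S$-unit equation over $\mathbb Q$ (Mahler 1933). For $B=0$, it makes $d$ a power of $p$. ∎

**Theorem 6.4.** *Let $F$ be a field of characteristic $p$, let $f,g\in F[x]$ have degree at least 2, and let $\Phi=(f,g)$. Let $C$ be a geometrically irreducible curve that contains infinitely many points of the orbit of $P\in F^2$. Then either*

(i) *$C$ is periodic, or*

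(ii) *$\deg f=\deg g$ is a power of $p$, and both polynomials are subadditive. More precisely, each is purely inseparable or falls into the Second Case of Theorem 3.2.*

*Proof.* If one coordinate of $P$ has a finite orbit, then $C$ is a vertical or horizontal line over a periodic point, and (i) holds. Otherwise we are in the situation of Section 5. We assume that $C$ is not periodic, and claim that each of $f$ and $g$ is purely inseparable or special.

In the hyperbolic case, this is Lemma 5.3(iii). Otherwise, by Lemma 5.1, we have $d_f,d_g\ge2$, and each $C_{ij}$ has normalization $\mathbb A^1$ or $\mathbb G_m$. If $\mathbb G_m$ occurs for $(i,j)$, then it occurs for all larger indices. The maps between these curves are monomials, so $f$ and $g$ are special. If only $\mathbb A^1$ occurs, then $x_0$ and $y_0$ have the same poles, and $XY$ is flat. Lemma 6.2 excludes (4.1), so that Theorem 4.1 proves the claim.

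If $d$ is not a power of $p$, then $f$ and $g$ are multiplicative by Theorem 3.2, contradicting Lemma 6.3. Hence $d$ is a power of $p$, and (ii) follows from Theorem 3.2. ∎

**Corollary 6.5.** *If $f$ and $g$ have degree at least 2 and are not both subadditive, then the return set* (1.1) *is a finite union of arithmetic progressions, for every point $P$ and every curve $C$.*

*Proof.* We may assume that $C$ is geometrically irreducible, and that the orbit and $R$ are infinite. Then $C$ is periodic, so that $R+m\subseteq R$ for some $m\ge1$. ∎

## 7. Additive polynomials

We write additive polynomials as elements of the ring $\kappa\{\tau\}$, where $\tau=x^p$, multiplication is composition, and $\tau a=a^p\tau$. This ring lies in the skew field $\kappa((\tau^{-1}))$. Laurent polynomials in $\tau$ act on $\kappa$. If $A$ has $\tau$-degree at most $e$, then $A(z)=O(|z|^{p^e})$ as $|z|\to\infty$.

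**Fact 7.1** (Small & Warfield 1984). A finitely generated prime algebra over a field of Gelfand–Kirillov dimension 1 is a finite module over its center.

**Theorem 7.2.** *Let $\varphi,\psi\in K\{\tau\}$ have degree at least 2 as polynomials in $x$, with $K$ finitely generated. Let $\xi,\eta,\delta\in K$, and suppose that $O_\varphi(\xi)\cap(O_\psi(\eta)+\delta)$ is infinite. Let $\mathcal R$ be the ring generated by $\varphi$ and $\psi$. Then the following hold.*

(i) *$\mathcal R$ is a finitely generated left module over $\mathbb F_p[\varphi]$.*

(ii) *Every root of a nonzero element of $\mathcal R$ has a finite orbit under $\varphi$.*

(iii) *Some additive polynomial of degree at least 2 commutes with both $\varphi$ and $\psi$.*

*Proof.* (i) Let $r$ and $r'$ be the $\tau$-degrees of $\varphi$ and $\psi$. Solving for one coefficient at a time, we find nonzero series $U=\sum_{i\ge0}u_i\tau^{-i}$ and $U'=\sum_{i\ge0}u_i'\tau^{-i}$ over $\kappa$, with $u_0u_0'\ne0$ and
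$$U\varphi=\tau^rU,\qquad U'\psi=\tau^{r'}U'.$$
Let $U'U^{-1}=\sum_{i\ge0}e_i\tau^{-i}$. We claim that all $e_i$ lie in $\overline{\mathbb F}_p$. We assume this for $i<N$ and prove it for $i=N$.

Let $U_N$ and $U_N'$ be the truncations after the term in $\tau^{-N}$. Let $K'$ be a finite extension of $K$ that contains $K^{1/p^N}$ and all $u_i,u_i',e_i$ with $i\le N$. We take a divisorial place $v$ of $K'$ at which $O_\varphi(\xi)$ is unbounded. We fix $j\ge N$ and let $z$ run through the given intersection, so that $|z|=|z|_v\to\infty$.

Almost all these $z$ have the form $\varphi^j(z_1)$ with $z_1\in K$. The difference $U_N\varphi^j-\tau^{rj}U_N$ has $\tau$-degree less than $rj-N$. Hence
$$U_N(z)=c+O(|z|^{1/p^{N+1}}),$$
where $c=U_N(z_1)^{p^{rj}}$ is a $p^j$th power in $K'$, and $|c|=|u_0z|$ for large $z$. Applying the same argument to $z-\delta$ and $\psi$, we get $U_N'(z)=c'+O(|z|^{1/p^{N+1}})$ for a $p^j$th power $c'$ in $K'$.

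Since $U_N'-\sum_{i\le N}e_i\tau^{-i}U_N$ has $\tau$-degree less than $-N$, we obtain
$$c'-\sum_{i<N}e_ic^{1/p^i}=e_Nc^{1/p^N}+O(|z|^{1/p^{N+1}}).$$
The left hand side and $c^{1/p^N}$ are $p^{j-N}$th powers in $K'$. Dividing by $c^{1/p^N}$ shows that $e_N$ is a limit of such powers. It is therefore a $p^{j-N}$th power in the completion $K'_v$, and this holds for every $j$.

The elements of $K_v'$ that are $p^j$th powers for all $j$ form a perfect field, which embeds into the residue field. The residue field is finitely generated, so this perfect field is finite. The claim follows.

It follows that $U\mathcal RU^{-1}\subseteq\overline{\mathbb F}_p((\tau^{-1}))$. If $A\in\mathcal R$ has leading term $a\tau^m$, then $UAU^{-1}$ has leading coefficient $au_0^{1-p^m}$. This lies in the finite field $\mathbb F_q=K(u_0)\cap\overline{\mathbb F}_p$. For fixed $m$, these leading coefficients together with 0 form an $\mathbb F_p$-subspace $H_m$ of $\mathbb F_q$.

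Left multiplication by $\varphi$ maps $H_m$ injectively into $H_{m+r}$, and hence bijectively for large $m$. So each $A\in\mathcal R$ of large degree is $\varphi A_1+A_2$, with $A_1,A_2\in\mathcal R$ of smaller degree. There are only finitely many elements of bounded degree, and (i) follows.

(ii) By (i), $\mathcal R$ is free of finite rank over $\mathbb F_p[\varphi]$. Right multiplication by $A\ne0$ is an injective endomorphism of this module, so its cokernel is torsion. Thus $BA=a(\varphi)$ for some $B\in\mathcal R$ and some nonzero polynomial $a$ over $\mathbb F_p$. The roots of $A$ lie in the kernel of $a(\varphi)$, which is finite and stable under $\varphi$.

(iii) The elements of $\mathcal R$ of $\tau$-degree at most $m$ form a space of dimension $O(m)$ over $\mathbb F_p$. Thus $\mathcal R$ is an infinite domain of Gelfand–Kirillov dimension 1. By Fact 7.1, its center is infinite, and so contains an element of positive $\tau$-degree. ∎

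## 8. Intersections of orbits

**Fact 8.1** (Coccia, Ghioca, Lee & Nam 2024, Section 3). If $f$ and $g$ have degree at least 2 and $O_f(\alpha)\cap O_g(\beta)$ is infinite, then there are $r,r'\ge1$ and $a,a'\ge0$ so that $\deg f^r=\deg g^{r'}$ and $f^{rn+a}(\alpha)=g^{r'n+a'}(\beta)$ for infinitely many $n$.

**Theorem 8.2.** *Let $F$ be a field of characteristic $p$, let $f,g\in F[x]$ have degree at least 2, and let $O_f(\alpha)\cap O_g(\beta)$ be infinite for some $\alpha,\beta\in F$. Then at least one of the following holds.*

(i) *$f$ and $g$ have a common iterate.*

(ii) *There are fixed points $b$ of $f$ and $b'$ of $g$ in $\overline F$ so that the shifts $f^{[b]}$ and $g^{[b']}$ are additive, and both commute with one additive polynomial of degree at least 2.*

*Proof.* We assume that (i) fails. By Fact 8.1, after passing to iterates and to later points of the orbits, we are in the situation of Section 5 with $C$ the diagonal. Thus $x_0=y_0$. The diagonal is not periodic, so Theorem 6.4(ii) holds.

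Let $(k,b,\varphi)$ and $(l,b',\psi)$ be the data in (2.1) for $f$ and $g$ given by Theorem 3.2. For a purely inseparable polynomial, we take exponent 1. We show that $k=l=1$. Suppose to the contrary that $k\ge l$ and $k\ge2$. Then $d_f\ge2$.

*Case $k=l$ and $b=b'$.* Write $\alpha=\xi^k+b$ and $\beta=\eta^k+b$. For some $k$th root of unity $\zeta$, we have $\varphi^n(\xi)=\zeta\psi^n(\eta)$ infinitely often. Replacing $\psi$ by $\zeta\psi\zeta^{-1}$ and $\eta$ by $\zeta\eta$, we may assume $\zeta=1$. If $n$ and $n+m$ are two such indices, then $\varphi^n(\xi)$ is a root of $\varphi^m-\psi^m$ with infinite orbit. By Theorem 7.2(ii), $\varphi^m=\psi^m$. Hence $f^m=g^m$, a contradiction.

*Case $(k,b)\ne(l,b')$.* If $d_g\ge2$, then $Z_f\ne Z_g$. By the last statement of Theorem 3.2(ii), a finite Galois subextension of $\Lambda_f\cap\Lambda_g$ cannot have degree divisible by $p$ over $X_0$. Since $k\ge l$, it follows that
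$$\Lambda_f\cap\Lambda_g\subseteq Z_f\cap Z_g\subsetneq Z_f.\tag{8.1}$$
In particular, $XY$ is not flat. By Lemma 5.1, we are in the hyperbolic case, and this also holds if $d_g=1$. We use the notation of Lemma 5.3, and let $n_0=[\kappa W_0:\kappa(x_0)]$. Then $[\kappa W_m:\kappa(x_m)]\le n_0$ for all $m\ge0$.

The group $\Theta=\mathrm{Aut}(\kappa/k_0)$ acts on $\kappa W_m$ through its action on $\kappa$, fixing $W_m$. Let $T_m$ be the compositum of the fields $\langle\theta x_m\rangle$ for $\theta\in\Theta$. These have genus 0 and index at most $n_0$ in $T_m$. By Lemma 2.3, all $T_m$ are flat, so that $T_0\subseteq\Lambda_f$.

If $d_g\ge2$, the same argument gives $T_0\subseteq\Lambda_g$. If $d_g=1$, we use the field $E$ from the proof of Lemma 5.1(i). The curve (5.1) is defined over $k_0$, so $\lambda(y_0)\in W_0$ by Fact 5.2(ii), and $T_0=X_0$. In both cases, using (8.1) in the first, $T_0$ is a proper subfield of $Z_f$. Thus $T_0$ has exactly one place $\mathfrak p$ over $x_0=b$, and its ramification index over $X_0$ is less than $k$.

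Since $d_f\ge2$, the polynomial $\varphi$ has a nonzero root. By (2.1), the extension $X_1/X_0$ then has a place over $x_0=b$ with ramification index $k$. Hence $\mathfrak p$ ramifies in $T_1/T_0$. Both fields are stable under $\Theta$, so $\mathfrak p$ has a finite $\Theta$-orbit. Consequently, every place of $\kappa W_m$ over $x_0=b$ has a finite $\Theta$-orbit, and is a $k_0$-point of the curve of $W_m$.

This applies to the zeros of $x_m-b$, of which there are at most $n_0$. We may assume $b\in K$. Then $\mathrm{Aut}(\kappa/L)$ permutes these zeros, and it acts on $k_0$-points through $G_m$. So each zero has a stabilizer of order at least $\#G_m/n_0$ in $G_m$, and hence ramification index at least $\#G_m/n_0$ over $X_0$.

On the other hand, (2.1) shows that $X_m/X_0$ is unramified at $x_m=b$. This index is therefore at most $n_0$, so that $\#G_m\le n_0^2$ for all $m$. But $[W_m:W_0]_{\rm sep}\ge d_f^m/n_0$ is unbounded, contradicting Lemma 5.3(ii).

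We have shown that $k=l=1$, and now return to the original polynomials. If $f$ is purely inseparable, then its shift by a fixed point is additive. Otherwise, $f$ and its iterates have the same field $\Lambda$, and $\mathrm{Gal}(\Lambda/X_0)$ is an abelian pro-$p$ group. Theorem 3.2 then shows that $f^{[b]}$ is additive for a fixed point $b$. The same holds for $g$. Finally, Theorem 7.2(iii) applies to $f^{[b]}$ and $g^{[b']}$, with $\xi=\alpha-b$, $\eta=\beta-b'$ and $\delta=b'-b$. ∎

This proves (C1). The following shows that (C2) fails.

**Example 8.3.** Let $\omega\in\mathbb F_{p^2}\setminus\mathbb F_p$, $F=\mathbb F_{p^2}(t)$, and $\delta=(1-\omega^{p-1})t^p\ne0$. We set
$$\begin{aligned}
f&=x+\omega^px^{p^4}+(\omega^p-\omega)x^{p^3}-\omega x^{p^2},\\
\psi&=x+\omega(x^{p^4}-x^{p^2}),\qquad g=\psi(x-\delta)+\delta,\qquad\alpha=t^p-t.
\end{aligned}$$
The element $\rho=\tau^4-\tau^2$ commutes with $\tau$ and $\omega$. We have $\psi=1+\omega\rho$ and $f=1+(\tau-1)\omega(\tau+1)\tau^2$, so that
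$$f\,(\tau-1)=(\tau-1)\,\psi.\tag{8.2}$$
In the following, $n$ is a power of $p^2$. Then $\psi^n=1+\omega\rho^n$ and $\rho^n=\tau^{4n}-\tau^{2n}$.

*The orbits have infinite intersection.* Let $\gamma=\omega^pt^p-\omega t$, so that $\alpha-\delta=\gamma/\omega$. By (8.2),
$$f^n(\alpha)=(\tau-1)(t+\omega\rho^n(t))=\alpha+\rho^n(\gamma)=\psi^n(\gamma/\omega)+\delta=g^n(\alpha).$$
These values are pairwise distinct.

*There is no common iterate.* For all $m\ge1$ we have $f^m(0)=0$, while $g^m(0)=\delta-\psi^m(\delta)\ne0$.

*No additive conjugates have commuting iterates.* The additive conjugates of $f$ and $g$ are the conjugates of $f$ and $\psi$ by nonzero scalars. Suppose that $A=c^{-1}f^mc$ commutes with $\psi^m$, and write $m=p^am'$ with $p\nmid m'$. In the ring of skew power series in $\tau$, the element $\psi^{p^a}=(\psi^m)^{1/m'}$ is a power series in $\psi^m-1$ with coefficients in $\mathbb F_p$. Hence $A$ commutes with $\psi^n$ for all large $n$, and so with $\omega\tau^{4n}-\omega\tau^{2n}$.

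When $2n$ exceeds the $\tau$-degree of $A$, the two summands contribute to different degrees, and $A$ commutes with each of them. It therefore commutes with $\tau^{2n}$ and with $\omega$. So $A$ contains only even powers of $\tau$, and the same is true of $f^m$. By the power series argument, it is also true of $f^n$ for large $n$. But (8.2) gives
$$f^n(\tau^2-1)=(\tau-1)\psi^n(\tau+1)=\tau^2-1+(\tau-1)\omega(\tau+1)\rho^n,$$
whose odd part $(\omega^p-\omega)\tau\rho^n$ is nonzero. This is a contradiction.

As predicted by Theorem 8.2, both $f$ and $\psi$ commute with $x^{p^2}$.

**Remark 8.4.** The example also shows that alternative (ii) of Theorem 6.4 cannot be omitted. When $f$ and $g$ are both subadditive and $C$ is not periodic, we have not determined the shape of the return set. Coccia, Ghioca, Lee & Nam (2024), Section 4, expect it to consist of arithmetic progressions and sets of the form $\{ap^{rj}+b:j\ge0\}$. For degrees at least 2, Corollary 6.5 reduces that question to this one case.

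## References

J. P. Bell, D. Ghioca & T. J. Tucker (2016). *The Dynamical Mordell–Lang Conjecture*. Mathematical Surveys and Monographs 210, American Mathematical Society.

R. L. Benedetto (2007). Preperiodic points of polynomials over global fields. *J. Reine Angew. Math.* **608**, 123–153.

A. Bridy (2016). The Artin–Mazur zeta function of a dynamically affine rational map in positive characteristic. *J. Théor. Nombres Bordeaux* **28**, 301–324.

S. Coccia, D. Ghioca, J. Lee & G. Nam (2024). Intersection of orbits for polynomials in characteristic $p$. arXiv:2408.06937.

P. Corvaja, D. Ghioca, T. Scanlon & U. Zannier (2021). The dynamical Mordell–Lang conjecture for endomorphisms of semiabelian varieties defined over fields of positive characteristic. *J. Inst. Math. Jussieu* **20**, 669–698.

J. von zur Gathen (2014). Normal form for Ritt's Second Theorem. *Finite Fields Appl.* **27**, 41–71. arXiv:1308.1135.

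D. Ghioca, T. J. Tucker & M. E. Zieve (2008). Intersections of polynomial orbits, and a dynamical Mordell–Lang conjecture. *Invent. Math.* **171**, 463–483.

D. Ghioca, T. J. Tucker & M. E. Zieve (2012). Linear relations between polynomial orbits. *Duke Math. J.* **161**, 1379–1410.

K. Mahler (1933). Zur Approximation algebraischer Zahlen. I. *Math. Ann.* **107**, 691–730.

F. Pakovich (2016). On semiconjugate rational functions. *Geom. Funct. Anal.* **26**, 1217–1243.

F. Pakovich (2018). On algebraic curves $A(x)-B(y)=0$ of genus zero. *Math. Z.* **288**, 299–310.

J. F. Ritt (1922). Prime and composite polynomials. *Trans. Amer. Math. Soc.* **23**, 51–66.

P. Samuel (1966a). Compléments à un article de Hans Grauert sur la conjecture de Mordell. *Publ. Math. IHÉS* **29**, 55–62.

P. Samuel (1966b). *Lectures on Old and New Results on Algebraic Curves*. Tata Institute of Fundamental Research.

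L. W. Small & R. B. Warfield, Jr. (1984). Prime affine algebras of Gelfand–Kirillov dimension one. *J. Algebra* **91**, 386–389.

H. Stichtenoth (2009). *Algebraic Function Fields and Codes*, second edition. Springer.

J. Xie (2017). The dynamical Mordell–Lang conjecture for polynomial endomorphisms of the affine plane. *Astérisque* **394**.

J. Xie & S. Yang (2025). Height arguments toward the dynamical Mordell–Lang problem in arbitrary characteristic. arXiv:2504.01563.

S. Yang (2024). Dynamical Mordell–Lang conjecture for totally inseparable liftings of Frobenius. *Math. Ann.* **389**.

S. Yang & A. Zheng (2026). Local height arguments toward the dynamical Mordell–Lang conjecture. arXiv:2605.11676.

J.-K. Yu (2003). A Sato–Tate law for Drinfeld modules. *Compositio Math.* **138**, 189–197.

U. Zannier (1993). Ritt's Second Theorem in arbitrary characteristic. *J. Reine Angew. Math.* **445**, 175–203.
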